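\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}

\def\FF{{\mathbb F}}
\def\F{{\mathcal F}}

\title{A short proof that the complex of free factors\\ is uniformly hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Using Stallings folds and a count of edges, we give a short proof of
  the theorem of Bestvina and Feighn that the complex of free factors
  is hyperbolic. The constant obtained is independent of the rank.
\end{abstract}
\tableofcontents

\section{Introduction}

Let $\FF$ be a free group of finite rank $n$. Its {\it complex of free
  factors} $\F$, which goes back to Hatcher and Vogtmann \cite{HV},
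has one vertex for each conjugacy class of nontrivial proper free
factors and one simplex for each chain of such factors. We use only
the 1-skeleton, with the path metric $d$ in which edges have length 1.
For $n=2$ there are no inclusions, and by convention $\langle
a\rangle$ is joined to $\langle b\rangle$ for every basis $a,b$. The
result is the Farey graph.

The model for the geometry of $\F$ is the curve complex of a surface,
which Masur and Minsky \cite{MM} showed to be hyperbolic. Its
hyperbolicity constant is now known to be independent of the surface
\cite{Aougab,Bowditch,CRS,HPW}, and some of the proofs are very short
\cite{HPW,PS}. Hyperbolicity of $\F$ is a theorem of Bestvina and
Feighn \cite{BF}. We give a short proof of it, in the following
stronger form.

\begin{main}
  For every $n\geq 2$ the complex $\F$ is hyperbolic, with a constant
  that does not depend on $n$.
\end{main}

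Explicitly, if the corners of a geodesic triangle are vertices of
$\F$, then each side lies within distance $3000$ of the union of the
other two. We have not tried to make this number small.

We know of two earlier routes to hyperbolicity. Bestvina and Feighn
work with the Lipschitz metric on Outer space. They project $\F$ to a
folding path, and control the projection by a close study of illegal
turns. The other route starts from the theorem of Handel and Mosher
\cite{HM} that the free splitting complex is hyperbolic, and passes to
$\F$ by an argument of Kapovich and Rafi \cite{KR}. Its first step was
simplified by Hilion and Horbez \cite{HH} and in the appendix of
\cite{BF2}, but these versions still comb paths, define projections,
and verify a contraction property. See \cite{HM2} for a recent
overview. We know of no earlier bound independent of the rank. Clay,
Qing and Rafi \cite{CQR} record as an open question whether the sphere
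graph, or one of the other complexes associated to $Out(\FF)$, has
such a bound.

The proof below uses neither Outer space nor the free splitting
complex, and it involves no projections to paths. Call a path in a
marked graph $G$ {\it long} if it crosses every edge at least four
times. Say that $G$ is {\it between} the free factors $A$ and $B$ if
no long path in $G$ is followed both by a loop from $A$ and by a loop
from $B$. We will see that the graphs between $A$ and $B$ trace out a
geodesic of $\F$, up to bounded error. There are three observations.
\begin{enumerate}[(i)]
\item Given a free factor $C$ and a marked graph $G$, one can fold
  from a graph near $C$ to $G$ without any cancellation in the loops
  of $C$.
\item If $H$ folds to $G$ and is far from $G$ in $\F$, then every
  circle in $H$ maps onto $G$, and $H$ has many more edges than $G$.
\item Consequently, if $H$ is far enough from $G$, any two long paths
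  in $H$ that fold without cancellation have images with a long path
  in common.
\end{enumerate}
Now let $G$ be between $A$ and $B$, and let $C$ be a third factor. Go
back a fixed distance from $G$ along the path in (i), to a graph $H$.
If both $A$ and $B$ shared long paths with $C$ in $H$, then by (iii)
they would share a long path with each other in $G$. So $H$ is between
$A$ and $C$ or between $C$ and $B$. This says that triangles are thin,
and a general criterion of Masur--Schleimer \cite{MS} and Bowditch
\cite{Bowditch} finishes the proof. The constant is uniform because
the growth in (ii) is by a power of $n$, while a graph of rank $n$ has
at most $3n-3$ topological edges.

Several ingredients are borrowed. Folds are due to Stallings
\cite{Stallings}. Bounded cancellation comes from \cite{Cooper}, and
the bound by volume from \cite{BFH}. The construction in (i) appears
in the proof of \cite[Lemma~6.1]{BF}, where the technique is credited
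to Handel, and the persistence of long legal segments is used
throughout \cite{BF}. Observations (ii) and (iii) are easy relatives
of the growth estimates for fold paths in \cite{HM,BF2,HM2} and of the
common descendants of \cite{HH}. A growth rate that improves with the
complexity is also behind Aougab's uniform bound for curve complexes
\cite{Aougab}, and the criterion is applied to curve complexes in
\cite{Bowditch,PS}. What we add is the notion of betweenness and the
direct deduction of thin triangles from (i)--(iii). Everything we use
beyond elementary facts about graphs is proved here, including the
criterion.

The following table compares the tools with those of \cite{BF}.

\begin{center}
\begin{tabular}{|r|l|}
\hline
In \cite{BF} & Here\\
\hline\hline
point of Outer space & finite marked graph\\
\hline
Lipschitz distance & ratio of numbers of edges\\
\hline
folding at speed 1 & any sequence of Stallings folds\\
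\hline
legal segment of length 3 & long legal path\\
\hline
left and right projections & betweenness\\
\hline
\end{tabular}
\end{center}

Section~\ref{s:review} recalls folds and bounded cancellation and
proves (i). Observations (ii) and (iii) occupy Sections~\ref{s:growth}
and \ref{s:long}, the main step being Proposition~\ref{merge}.
Section~\ref{s:hyp} contains the criterion, and Section~\ref{s:thin}
checks its hypotheses. Until the last paragraph of the paper we assume
$n\geq 3$.

\section{Review}\label{s:review}

\noindent{\bf Marked graphs.}
A {\it core graph} is a finite connected graph in which every vertex
has valence at least 2. A {\it marked graph} is a core graph $G$ with
an identification $\pi_1(G)\cong\FF$, defined up to conjugation. We
write $|G|$ for the number of edges of $G$. Vertices of valence 2 are
allowed, and subdividing changes $|G|$. The vertices of valence at
least 3 cut $G$ into {\it topological edges}. By Euler characteristic
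there are at most $3n-3$ of these.

A {\it path} is an edge path, and its {\it length} is its number of
edges. It is {\it immersed} if no oriented edge $e$ in it is followed
by its reverse $\bar e$. When we count how often a path crosses an
edge, both directions count. A {\it circle} is a subgraph homeomorphic
to $S^1$.

The conjugacy class of a nontrivial $a\in\FF$ is represented by a
unique immersed loop in $G$. Let $a|G$ be the bi-infinite periodic
path that winds around this loop. For a free factor $A$, an {\it
  $A$-path} in $G$ is a finite subpath of $a|G$ for some nontrivial
$a\in A$. Subpaths and reverses of $A$-paths are $A$-paths. The notion
depends only on the conjugacy class of $A$, and we use the same letter
for a factor and for its class.

\vskip 0.3cm
\noindent{\bf Folding paths.}
A {\it morphism} of graphs sends vertices to vertices and edges to
edges. A {\it fold} is the quotient morphism that identifies two
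oriented edges with the same initial vertex and distinct terminal
vertices. It is a homotopy equivalence, and it lowers the number of
edges by one.

Stallings \cite{Stallings} observed that a morphism from a finite
connected graph to a core graph which induces an isomorphism on
$\pi_1$ is, up to isomorphism, a composition of folds. Indeed, as long
as the morphism is not locally injective, two oriented edges with the
same initial vertex have the same image. Their terminal vertices
differ, by injectivity on $\pi_1$, so we may fold them. We end with an
immersion that is an isomorphism on $\pi_1$. Such an immersion is an
embedding, and it is onto because the target is a core graph.

A {\it folding path} is a sequence $G_0\to G_1\to\cdots\to G_m$ of
marked graphs and folds respecting the markings. We call the
composition $f:G_0\to G_m$ a {\it folding map}. A path $\sigma$ in
$G_0$ is {\it legal} (for $f$) if $f(\sigma)$ is immersed. The image
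of a legal path in every $G_i$ is then immersed.

\begin{lemma}[bounded cancellation]\label{bcc}
  Let $f:H\to G$ be a folding map and let $\sigma$ be a legal $A$-path
  in $H$ of length $>2|H|$. Let $\sigma'$ be obtained by removing
  $|H|$ edges from each end of $\sigma$. Then $f(\sigma')$ is an
  $A$-path in $G$.
\end{lemma}

\begin{proof}
  The number of folds is $|H|-|G|<|H|$. By induction it is enough to
  show that, when $f$ is a single fold, removing one edge from each
  end suffices.

  Say $f$ identifies $e_1$ and $e_2$, with terminal vertices $v_1\neq
  v_2$, and say $\sigma$ is a subpath of $a|H$. The image of $a|H$
  backtracks exactly at the subpaths $\bar e_1e_2$ and $\bar e_2e_1$,
  which we call {\it bad pairs}. Consider a bad pair with its two
  neighboring edges, say $x\bar e_1e_2y$. The edge $y$ starts at $v_2$
  and $a|H$ is immersed, so $y\notin\{\bar e_1,\bar e_2\}$. Also
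  $e_2\notin\{\bar e_1,\bar e_2\}$. Thus no bad pair begins with this
  $e_2$ or this $y$, and consecutive bad pairs are separated by at
  least one edge. Moreover $f(\bar x)\neq f(y)$: the edges $\bar x$
  and $y$ start at distinct vertices, and the only such pair of edges
  identified by $f$ is $\{\bar e_1,\bar e_2\}$.

  So deleting all bad pairs from $a|H$ and applying $f$ gives an
  immersed path, which must be $a|G$. Since $\sigma$ is legal it
  contains no bad pair, and only its first and last edges can be
  deleted.
\end{proof}

\vskip 0.3cm
\noindent{\bf Folding from a free factor.}
We say that a free factor is {\it carried by a proper subgraph} of $G$
if it is conjugate into $\pi_1(P)$ for some connected subgraph $P\neq
G$.

\begin{lemma}\label{paths}
  Let $C$ be a vertex of $\F$ and $G$ a marked graph. There is a
  folding path $G_0\to\cdots\to G_m=G$ such that
  \begin{itemize}
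  \item $C$ is carried by a proper subgraph of $G_0$, and
  \item for every $i$, all $C$-paths in $G_i$ are legal for $G_i\to G$.
  \end{itemize}
\end{lemma}

We call this a folding path {\it from $C$ to $G$}.

\begin{proof}
  Let $\Gamma$ be the core of the cover of $G$ corresponding to $C$,
  with its immersion $\Gamma\to G$. Choose a vertex $v$ of $\Gamma$,
  with image $u$. Then $\pi_1(\Gamma,v)$ is a proper free factor of
  $\pi_1(G,u)$. Represent a basis of a complementary factor by
  immersed paths from $u$ to $u$. For each of these paths attach to
  $\Gamma$ at $v$ a subdivided loop that maps to it. We obtain a graph
  $G_0\supsetneq\Gamma$ and a morphism $G_0\to G$ that is an
  isomorphism on $\pi_1$. Factor it into folds, and mark each $G_i$ by
  its map to $G$.

  At every vertex of $G_0$ there are two outgoing oriented edges with
  distinct images in $G$. This property passes to the quotients $G_i$,
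  so they are core graphs. For nontrivial $c\in C$, the path $c|G_0$
  lies in $\Gamma$, so its image in $G$ is immersed. Its image in
  $G_i$ is therefore immersed as well. This image is $c|G_i$, and it
  is legal.
\end{proof}

\section{Distance in $\F$ and the number of edges}\label{s:growth}

Let $P\neq G$ be a connected subgraph of a marked graph $G$. Then
$\pi_1(P)$ is a free factor. It is a proper one, for otherwise $G$
would be obtained from $P$ by attaching trees and would have a vertex
of valence 1. So if $P$ contains a circle it defines a vertex of $\F$,
which we also call $P$.

For every marked graph $G$ choose a circle in $G$, and let $\pi(G)$ be
the corresponding vertex of $\F$. We abbreviate $d(A,\pi(G))$ to
$d(A,G)$ and $d(\pi(H),\pi(G))$ to $d(H,G)$. Distances may be infinite
until we have seen that $\F$ is connected. The next lemma is standard;
compare \cite[Lemma~3.1]{BF}.

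\begin{lemma}\label{near}
  Let $G$ be a marked graph.
  \begin{enumerate}[(1)]
  \item If $\alpha$ is a circle in $G$, then $d(\alpha,G)\leq 2$.
  \item If a vertex $A$ of $\F$ is carried by a proper subgraph of
    $G$, then $d(A,G)\leq 4$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1): Let $\beta$ be the chosen circle. If $\alpha\neq\beta$, some
  edge $e$ lies in $\alpha$ and not in $\beta$. Removing the interior
  of $e$ leaves a connected graph $P\supset\beta$, and for a base
  vertex on $\alpha$ we have $\pi_1(G)=\pi_1(P)*\pi_1(\alpha)$. As
  $\beta$ defines a free factor of $\pi_1(P)$, there is a basis of
  $\FF$ with two members represented by $\alpha$ and $\beta$. These
  two generate a free factor, which is proper because $n\geq 3$.

  (2): Let $P$ be the subgraph and $\alpha$ a circle in $P$. Then
  $d(A,P)\leq 1$ and $d(P,\alpha)\leq 1$. Now apply (1).
\end{proof}

\begin{lemma}[growth]\label{growth}
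  Let $f:H\to G$ be a folding map with $d(H,G)>6$. Then:
  \begin{enumerate}[(1)]
  \item $|H|\geq n|G|$;
  \item if $\sigma$ is an immersed path in $H$ of length at least
    $k|H|$, where $k$ is a positive integer, then $f(\sigma)$ crosses
    every edge of $G$ at least $k$ times.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Fix an edge $e$ of $G$, and remove from $H$ the interiors of all
  edges that map to $e$. Suppose a circle $\alpha$ remains. Its image
  misses $e$, so the factor it defines is carried by a proper subgraph
  of $G$. Lemma~\ref{near} then gives $d(H,G)\leq 2+4$, a
  contradiction. So what remains is a forest.

  Since $H$ has rank $n$, at least $n$ edges were removed. Summing
  over $e$ gives (1). An immersed path in a forest repeats no edge, so
  every immersed path in $H$ of length $|H|$ crosses one of the
  removed edges. This gives (2).
\end{proof}

\begin{cor}\label{step}
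  Consecutive graphs on a folding path are at distance at most $6$.
\end{cor}

\begin{proof}
  If $H\to G$ is a fold, then $|H|=|G|+1<n|G|$.
\end{proof}

In particular, by Lemmas~\ref{paths} and \ref{near}, every vertex is
at finite distance from a fixed $\pi(G)$. So $\F$ is connected.

\section{Long legal paths}\label{s:long}

\begin{definition}
  A path in a marked graph $G$ is {\it long} if it crosses every edge
  of $G$ at least four times. Given vertices $A,B$ of $\F$, the graph
  $G$ is {\it between $A$ and $B$} if no long path in $G$ is both an
  $A$-path and a $B$-path.
\end{definition}

\begin{prop}[long legal paths merge]\label{merge}
  Let $f:H\to G$ be a folding map with $d(H,G)>54$. Suppose $H$
  contains a long legal $A$-path and a long legal $B$-path. Then some
  long path in $G$ is both an $A$-path and a $B$-path.
\end{prop}

\begin{proof}
  We first choose graphs
  $$H=H_0\to H_1\to H_2\to H_3\to H_4\to H_5=G$$
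  along the folding path with $d(H_{j-1},H_j)>6$ for $j=1,\dots,5$.
  For $j\leq 4$, let $H_j$ be the first graph after $H_{j-1}$ at
  distance $>6$ from it. By Corollary~\ref{step} that distance is at
  most 12. Hence $d(H_j,G)>54-12j\geq 6$ for $j\leq 4$, so each choice
  is possible and $d(H_4,G)>6$.

  Let $E$ be a longest topological edge of $H_1$, oriented and viewed
  as a path, and let $w$ be its image in $G$. We show that $w$ is the
  required path.

  \smallskip
  {\it The path $w$ is an $A$-path and a $B$-path.} Let $\sigma$ be a
  long legal $A$-path in $H$. Its length is at least $4|H|$. Removing
  $|H|$ edges from each end leaves a path $\sigma'$ of length at least
  $2|H|$, and $f(\sigma')$ is an $A$-path by Lemma~\ref{bcc}. The
  image $\tau$ of $\sigma'$ in $H_1$ is immersed, and by
  Lemma~\ref{growth}(2) it crosses every edge of $H_1$ at least twice.

  We claim that $\tau$ contains $E$ or its reverse. Cut $\tau$ at its
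  visits to vertices of valence at least 3. As $\tau$ is immersed,
  each piece runs in one direction along a topological edge, and all
  pieces other than the first and last are entire topological edges.
  If the claim fails, then at most two pieces run along $E$, and
  neither covers all of it. Some edge in $E$ is then crossed at most
  once, a contradiction.

  So $w$ or its reverse is a subpath of $f(\sigma')$, and $w$ is an
  $A$-path. The choice of $E$ did not involve $A$, so by the same
  argument $w$ is a $B$-path.

  \smallskip
  {\it The path $w$ is long.} Since $n\geq 3$ we have $n^3\geq
  4(3n-3)$. By three applications of Lemma~\ref{growth}(1), the length
  of $E$ is at least
  $$\frac{|H_1|}{3n-3}\ \geq\ \frac{n^3\,|H_4|}{3n-3}\ \geq\ 4|H_4|.$$
  The image of $E$ in $H_4$ has the same length as $E$, and it is
  immersed because $w$ is. By Lemma~\ref{growth}(2) for $H_4\to G$,
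  the path $w$ crosses every edge of $G$ at least four times.
\end{proof}

\begin{cor}\label{between}
  Suppose $G$ is between $A$ and $B$. Let $H$ be a graph on a folding
  path from $C$ to $G$, with $d(H,G)>54$.
  \begin{enumerate}[(1)]
  \item The graph $H$ is between $A$ and $C$, or between $C$ and $B$.
  \item If $C=A$, then $H$ is between $A$ and $B$.
  \end{enumerate}
\end{cor}

\begin{proof}
  If either statement fails, then $H$ contains a long $A$-path and a
  long $B$-path, each of which is also a $C$-path. All $C$-paths are
  legal for $H\to G$. By Proposition~\ref{merge}, $G$ is not between
  $A$ and $B$, contrary to assumption.
\end{proof}

\section{Hyperbolicity}\label{s:hyp}

The next proposition is a form of the ``guessing geodesics'' criterion
of Masur--Schleimer \cite{MS} and Bowditch
\cite[Proposition~3.1]{Bowditch}. We include the usual argument
(compare also \cite{HPW}), which gives explicit constants. Write
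$N_r(Y)$ for the closed $r$-neighborhood of a set $Y$. All geodesics
below begin and end at vertices.

\begin{prop}\label{criterion}
  Let $X$ be a connected graph and $h$ a positive integer. Suppose
  that to all vertices $x,y$ is assigned a set of vertices $S(x,y)$,
  so that:
  \begin{enumerate}[(i)]
  \item (Neighbors) If $d(x,y)\leq 1$, then $S(x,y)\subset
    N_h(\{x,y\})$.
  \item (Chains) $S(x,y)$ contains a sequence $x=p_0,p_1,\dots,p_m=y$
    with $d(p_i,p_{i+1})\leq h$.
  \item (Thin Triangles) $S(x,y)\subset N_h(S(x,z)\cup S(z,y))$ for
    every vertex $z$.
  \end{enumerate}
  Let $k$ be the largest integer with $2^{k-1}<4h(k+4)+2$, and set
  $D=h(k+3)$. Then every geodesic $\gamma$ from $x$ to $y$ satisfies
  $$S(x,y)\subset N_D(\gamma)\qquad\text{and}\qquad
  \gamma\subset N_{2D+h}(S(x,y)),$$
  and each side of a geodesic triangle lies within $3D+2h$ of the
  union of the other two. In particular, $X$ is hyperbolic.
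\end{prop}

\begin{proof}
  If a geodesic $[u,v]$ has length at most $2^j$, with $j\geq 0$, then
  \begin{equation}\label{log}
    S(u,v)\subset N_{(j+1)h}([u,v]).
  \end{equation}
  For $j=0$ this is (i). The inductive step is (iii), with $z$ a
  middle vertex of $[u,v]$.

  Let $R$ be the largest value of $d(p,[u,v])$, where $[u,v]$ is a
  subsegment of $\gamma$ and $p\in S(u,v)$. It exists by \eqref{log}.
  Fix $[u,v]$ and $p$ realizing $R$, and a vertex $q\in[u,v]$ with
  $d(p,q)=R$. Let $[u',v']$ be the part of $[u,v]$ within distance
  $2R+2h+1$ of $q$. Then $[u,v]$ is a concatenation of at most three
  pieces: the middle piece $[u',v']$, and those of $[u,u']$ and
  $[v',v]$ that are not single points. An outer piece, if present, is
  at distance $2R+2h+1$ from $q$.

  Applying (iii) at most twice, we find a piece $[s,t]$ such that $p$
  is within $2h$ of $S(s,t)$. By the definition of $R$ we get
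  $d(q,[s,t])\leq R+2h+R$, so $[s,t]$ is the middle piece. Its length
  is at most $4R+4h+2$. If $j$ is the least integer with $2^j\geq
  4R+4h+2$, then \eqref{log} gives $R\leq 2h+(j+1)h=h(j+3)$. Hence
  $$2^{j-1}<4R+4h+2\leq 4h(j+4)+2.$$
  So $j\leq k$ and $R\leq D$. This proves the first inclusion.

  For the second, take $p_0,\dots,p_m$ from (ii) and choose
  $q_i\in\gamma$ within $D$ of $p_i$, with $q_0=x$ and $q_m=y$. The
  subsegments of $\gamma$ joining $q_i$ to $q_{i+1}$ cover $\gamma$
  and have length at most $2D+h$. So every point of $\gamma$ is within
  $D+h/2$ of some $q_i$, and hence within $2D+h$ of $p_i$.

  Finally, consider a geodesic triangle with corners $x,y,z$. A point
  of the side $[x,y]$ is within $2D+h$ of $S(x,y)$, so within $2D+2h$
  of $S(x,z)\cup S(z,y)$, and so within $3D+2h$ of the other two
  sides.
\end{proof}

\section{Thin Triangles}\label{s:thin}

For vertices $A,B$ of $\F$ set
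$$S(A,B)=\{A,B\}\cup\{\pi(G)\mid G\text{ is between $A$ and $B$}\}.$$

\begin{prop}\label{check}
  The sets $S(A,B)$ satisfy the hypotheses of
  Proposition~\ref{criterion} with $h=60$.
\end{prop}

\begin{proof}
  {\it Neighbors.} By symmetry we may assume $A\leq B$. Let $G$ be
  between $A$ and $B$, and let $a$ be a member of a basis of $A$.
  Every finite subpath of $a|G$ is both an $A$-path and a $B$-path, so
  none is long. Since $a|G$ is periodic, it must miss an edge. Thus
  $\langle a\rangle$ is carried by a proper subgraph, and
  Lemma~\ref{near} gives $d(A,G)\leq 1+4$.

  \smallskip
  {\it Chains.} Let $G$ be a marked rose in which $B$ is represented
  by a subrose. Then $d(B,G)\leq 4$. No $B$-path in $G$ is long, so
  $G$ is between $A$ and $B$. Take a folding path $G_0\to\cdots\to
  G_m=G$ from $A$ to $G$, and note that $d(A,G_0)\leq 4$. Let $i$ be
  the least index with $d(G_i,G)\leq 54$. If $i=0$, the sequence
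  $A,\pi(G),B$ has steps of size at most 58. Otherwise consider
  $$A,\ \pi(G_0),\ \dots,\ \pi(G_{i-1}),\ \pi(G),\ B.$$
  This sequence lies in $S(A,B)$ by Corollary~\ref{between}(2), and
  its steps have size at most $6+54$ by Corollary~\ref{step}.

  \smallskip
  {\it Thin Triangles.} Let $C$ be any vertex. Both $A$ and $B$ belong
  to $S(A,C)\cup S(C,B)$, so it remains to consider $\pi(G)$ for $G$
  between $A$ and $B$. Take a folding path $G_0\to\cdots\to G_m=G$
  from $C$ to $G$, and again let $i$ be the least index with
  $d(G_i,G)\leq 54$. If $i=0$, then $\pi(G)$ is within 58 of $C$.
  Otherwise $54<d(G_{i-1},G)\leq 60$, and $\pi(G_{i-1})$ belongs to
  $S(A,C)\cup S(C,B)$ by Corollary~\ref{between}(1).
\end{proof}

\begin{thm}
  For every $n\geq 2$, each side of a geodesic triangle in $\F$ with
  corners at vertices lies within $3000$ of the union of the other
  two. For $n\geq 3$, every geodesic from $A$ to $B$ is within
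  Hausdorff distance $2000$ of $S(A,B)$.
\end{thm}

\begin{proof}
  For $n\geq 3$ combine Propositions~\ref{criterion} and \ref{check}.
  With $h=60$ we have $k=12$ and $D=900$, so $2D+h=1860$ and
  $3D+2h=2820$.

  For $n=2$ the statement is classical, and we recall the reason.
  Every embedded cycle in the Farey graph bounds an ideal polygon in
  the hyperbolic plane, and this polygon is a union of Farey triangles
  with vertices on the cycle. Let $e$ be an edge of a side $\gamma$ of
  a geodesic triangle. If $e$ does not lie on another side, then it
  lies on an embedded cycle contained in the union of the three sides.
  Some vertex of this cycle is adjacent to both ends of $e$. Such a
  vertex cannot lie on the geodesic $\gamma$, so it lies on another
  side. Hence $\gamma$ is within distance 2 of the other two sides.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aougab} T.~Aougab, {\it Uniform hyperbolicity of the graphs of
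    curves}, Geom. Topol. {\bf 17} (2013), 2855--2875.

\bibitem{BF} M.~Bestvina and M.~Feighn, {\it Hyperbolicity of the
    complex of free factors}, Adv. Math. {\bf 256} (2014), 104--155;
  arXiv:1107.3308.

\bibitem{BF2} M.~Bestvina and M.~Feighn, {\it Subfactor projections},
  J. Topol. {\bf 7} (2014), 771--804; arXiv:1211.1730.

\bibitem{BFH} M.~Bestvina, M.~Feighn and M.~Handel, {\it Laminations,
    trees, and irreducible automorphisms of free groups}, Geom. Funct.
  Anal. {\bf 7} (1997), 215--244.

\bibitem{Bowditch} B.~H.~Bowditch, {\it Uniform hyperbolicity of the
    curve graphs}, Pacific J. Math. {\bf 269} (2014), 269--280.

\bibitem{CQR} M.~Clay, Y.~Qing and K.~Rafi, {\it Uniform fellow
    traveling between surgery paths in the sphere graph},
  arXiv:1610.05832.

\bibitem{CRS} M.~Clay, K.~Rafi and S.~Schleimer, {\it Uniform
    hyperbolicity of the curve graph via surgery sequences}, Algebr.
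  Geom. Topol. {\bf 14} (2014), 3325--3344.

\bibitem{Cooper} D.~Cooper, {\it Automorphisms of free groups have
    finitely generated fixed point sets}, J. Algebra {\bf 111} (1987),
  453--456.

\bibitem{HM} M.~Handel and L.~Mosher, {\it The free splitting complex
    of a free group, I: hyperbolicity}, Geom. Topol. {\bf 17} (2013),
  1581--1672.

\bibitem{HM2} M.~Handel and L.~Mosher, {\it Relative free splitting and
    free factor complexes: An overview}, arXiv:2607.19249.

\bibitem{HV} A.~Hatcher and K.~Vogtmann, {\it The complex of free
    factors of a free group}, Quart. J. Math. Oxford (2) {\bf 49}
  (1998), 459--468.

\bibitem{HPW} S.~Hensel, P.~Przytycki and R.~C.~H.~Webb, {\it 1-slim
    triangles and uniform hyperbolicity for arc graphs and curve
    graphs}, J. Eur. Math. Soc. {\bf 17} (2015), 755--762.

\bibitem{HH} A.~Hilion and C.~Horbez, {\it The hyperbolicity of the
    sphere complex via surgery paths}, J. Reine Angew. Math. {\bf 730}
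  (2017), 135--161; arXiv:1210.6183.

\bibitem{KR} I.~Kapovich and K.~Rafi, {\it On hyperbolicity of free
    splitting and free factor complexes}, Groups Geom. Dyn. {\bf 8}
  (2014), 391--414.

\bibitem{MM} H.~Masur and Y.~Minsky, {\it Geometry of the complex of
    curves I: Hyperbolicity}, Invent. Math. {\bf 138} (1999),
  103--149.

\bibitem{MS} H.~Masur and S.~Schleimer, {\it The geometry of the disk
    complex}, J. Amer. Math. Soc. {\bf 26} (2013), 1--62.

\bibitem{PS} P.~Przytycki and A.~Sisto, {\it A note on acylindrical
    hyperbolicity of mapping class groups}, Adv. Stud. Pure Math. {\bf
    73} (2017), 255--264.

\bibitem{Stallings} J.~R.~Stallings, {\it Topology of finite graphs},
  Invent. Math. {\bf 71} (1983), 551--565.

\end{thebibliography}

\end{document}
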